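\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gauge}[1]{\langle #1\rangle}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bP}{\mathbf{P}}
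\newcommand{\bE}{\mathbf{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\newcommand{\EX}[1]{^{(#1)}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Gaussian approximations for the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $t$ be uniform in $[T,2T]$. We couple $\log\zeta(\frac12+\I t)$, jointly with finitely many of its shifts, to a Gaussian vector. The difference is of size $O(1)$, even when the Gaussian vector is conditioned on a large deviation. No unproved hypothesis is used. It follows that the Gaussian approximation of $\proba[\log|\zeta(\frac12+\I t)|\geq V]$ is valid in the whole range $V=o(\log\log T)$, as conjectured by Radziwi\l\l. The same holds for the argument of $\zeta$ and for angular sectors of the right half-plane. We also bound the error in Selberg's central limit theorem by $O((\log\log T)^{-1/2})$ on all convex sets, which removes the factor $(\log\log\log T)^2$ from the estimate of Selberg and Tsang. Finally, we show that the number of sign changes of $S(t)$ in $[T,2T]$ has order of magnitude $T\log T/\sqrt{\log\log T}$.
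\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $T$ be a large real number and $t$ a uniform random point of $[T,2T]$. We regard
$$Z=\log\zeta(\tfrac12+\I t)=\log|\zeta(\tfrac12+\I t)|+\I\pi S(t)$$
as a random vector of the plane, the logarithm being continued horizontally from $+\infty$. Set
$$L=\sum_{p\leq T}\frac1p=\log\log T+O(1).$$
By Selberg's central limit theorem \cite{Sel46,Tsa84,Sel92}, $Z/\sqrt{L/2}$ converges in law to the standard Gaussian distribution of $\R^2$. In particular, for $V=O(\sqrt L)$,
\begin{equation}\label{eq:clt}
\proba\big[\log|\zeta(\tfrac12+\I t)|\geq V\big]=(1+o(1))\int_V^\infty\frac{\E^{-x^2/L}}{\sqrt{\pi L}}\,dx.
\end{equation}
This raises two questions. The first is to find the \emph{normality zone}, that is, the largest range of $V$ in which \eqref{eq:clt} holds. The second is to bound the \emph{speed of convergence}.

M\'eliot and Nikeghbali \cite{MN22} treat both questions for random vectors that converge in the mod-Gaussian sense. One of their main examples is the logarithm of the characteristic polynomial of a random unitary matrix, which is the usual model for $Z$. For $Z$ itself, mod-Gaussian convergence is an open conjecture. In this article we obtain the predicted normality zone and Berry--Esseen bound for $Z$ without this conjecture, and without the Riemann hypothesis.

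\subsection{Notational conventions}
Vectors of $\C^d=\R^{2d}$ are written in bold, with coordinates $\bz=(z\EX1,\ldots,z\EX d)$ and Euclidean norm $\|\bz\|$. The letter $p$ denotes a prime, and $\rho=\beta+\I\gamma$ a non-trivial zero of $\zeta$, counted with multiplicity. The positive constants $c$ and $C$ may change from line to line. They depend at most on $d$ unless a subscript says otherwise, and so do the constants implied by $O$ and $\ll$. The height $T$ is always large enough.

We fix an even smooth function $g:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported on $[-1,1]$, such that
\begin{equation}\label{eq:gevrey}
g(y)=\int_\R\widehat g(\xi)\,\E^{-\I\xi y}\,d\xi,\qquad |\widehat g(\xi)|\ll\exp(-|\xi|^{2/3}).
\end{equation}
One can take the convolution of $1_{[-3/4,3/4]}$ with the uniform densities on all the intervals $[-a_n,a_n]$, where $a_n$ is proportional to $n^{-5/4}$ and $\sum_n a_n=\frac14$.

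Since $\log|\zeta|$ tends to $-\infty$ at the zeros, we measure errors with the asymmetric gauge
$$\gauge z=|\Im z|+(\Re z)_++\sqrt{(\Re z)_-},\qquad\gauge\bz=\max_r\,\gauge{z\EX r}.$$
It is subadditive, and $\gauge\bz\leq1+2\|\bz\|$.

\subsection{The mod-Gaussian prediction}
In the form given by Kowalski and Nikeghbali \cite{KN12}, the conjecture of Keating and Snaith \cite{KS00} predicts that
$$\esper\big[\E^{z\EX1\Re Z+z\EX2\Im Z}\big]\,\exp\!\Big(-\frac L4\big((z\EX1)^2+(z\EX2)^2\big)\Big)$$
converges near the origin to an explicit function $\psi$ with $\psi(0)=1$. If this convergence were uniform on a complex neighbourhood of the origin, the theory of \cite{FMN16,MN22} would give an error $O(L^{-1/2})$ on convex sets, and the normality zone $o(L)$. At the scale $L$, the function $\psi$ would correct the Gaussian tails and break their rotational symmetry.

For random matrices, such moment asymptotics are now known even at several points for the circular $\beta$-ensembles \cite{CMNN26}. For $\zeta$ they are open, even under the Riemann hypothesis.

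\subsection{Earlier results}
To our knowledge, the best bound on the speed of convergence is the following one; see also \cite{Rob22} for several shifts in the Dudley distance.

\begin{theorem}[Speed of convergence, \cite{Tsa84,Sel92}]
The Kolmogorov distance to the standard Gaussian law is $O((\log L)^2/\sqrt L)$ for $\Re Z/\sqrt{L/2}$, and $O(\log L/\sqrt L)$ for $\Im Z/\sqrt{L/2}$.
\end{theorem}

For the tails, Radziwi\l\l\ proved the next result, and he conjectured that the true range is $V=o(L)$.

\begin{theorem}[Moderate deviations, \cite{Rad11}]
For every $\eps>0$, the formula \eqref{eq:clt} holds for $0\leq V\leq L^{3/5-\eps}$.
\end{theorem}

Inoue \cite{Ino19} extended the upper bound in \eqref{eq:clt} to $V=o(L^{2/3})$. When $V\sim kL$ with $0<k<2$ fixed, Arguin and Bailey \cite{AB23,AB25} determined the tail up to constant factors. The moments $\esper[|\zeta(\frac12+\I t)|^{2k}]$ are likewise known up to constant factors for $0\leq k\leq2$ \cite{HRS19,HS22}, and for all $k\geq0$ under the Riemann hypothesis \cite{Sou09,Har13}.

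The number of sign changes of $S$ in $[T,2T]$ was studied in \cite{Sel46,Gho81,Tsa84,Sel92}. It is known to lie between $T\log T\,\E^{-C(\log L)^2}$ and $C\,T\log T\,(\log L)/\sqrt L$, and the expected order is $T\log T/\sqrt L$.

\subsection{Main results and outline of the article}
Take any shifts $u\EX1,\ldots,u\EX d\in[-\frac T2,\frac T2]$, and set
$$\bZ=\Big(\log\zeta\big(\tfrac12+\I t+\I u\EX r\big)\Big)_{1\leq r\leq d},\qquad
\bG=\Big(\sum_{p\leq T}\Gamma_p\,p^{-1/2-\I u\EX r}\Big)_{1\leq r\leq d},$$
where the $\Gamma_p$ are independent standard complex Gaussian variables, $\esper[|\Gamma_p|^2]=1$. The convergence in law of such vectors $\bZ$ after normalisation is studied in \cite{Bou10}. Call \emph{$A$-weight} a function $\omega:\C^d\to(0,\infty)$ such that $\omega(\bz+\by)\leq\E^{A\|\by\|}\,\omega(\bz)$ for all $\by$ and $\bz$. Our main result, Theorem \ref{thm:coupling}, is a coupling of $\bZ$ and $\bG$ such that, for every $A\geq0$ and every $A$-weight,
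$$\esper\big[\omega(\bG)\,\E^{c\gauge{\bZ-\bG}}\big]\leq C_A\,\esper[\omega(\bG)].$$
A weight can tilt $\bG$ exponentially, or confine it to a window of bounded size. Thus the error stays bounded on events whose probability is any fixed negative power of $\log T$. This has the following consequences.
\begin{itemize}
\item The convex distance between $Z$ and its Gaussian approximation is $O(L^{-1/2})$ (Theorem \ref{thm:convex}).
\item For $0\leq V\leq cL$, the formula \eqref{eq:clt} holds with relative error $O((V+\sqrt L)/L)$. This proves Radziwi\l\l's conjecture. There are similar estimates for both tails of $S(t)$ and for the sectors of the right half-plane (Theorem \ref{thm:deviations}).
\item One has $\esper[|\zeta(\frac12+\I t)|^{2k}]=(1+O(k))(\log T)^{k^2}$ uniformly for $0\leq k\leq c$, and likewise for shifted moments and for exponential moments of $S(t)$ (Theorem \ref{thm:moments}).
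\item The number of sign changes of $S$ in $[T,2T]$ is of order $T\log T/\sqrt L$ (Theorem \ref{thm:signs}).
\end{itemize}
We do not obtain the function $\psi$. In the directions where $|\zeta|$ is small, our asymptotic formulas stop at the scale $L^{2/3}$.

Section \ref{sec:primes} contains the arithmetic. We show that Selberg's approximation of $\log\zeta$ by a sum over primes holds, with the same constants, under \emph{every} change of measure $|R(t)|^2\,dt$ by a short polynomial $R$. The general plan is that of \cite{Sel46}, and the uniformity in $R$ comes from Lemma \ref{lem:multiplier}.

Section \ref{sec:coupling} builds the coupling. Splitting the primes into blocks, and replacing functions of the blocks by short polynomials, are ideas from \cite{Har13,ABR20}. Here we reveal noisy versions of the blocks one after the other, so that each conditional law of $t$ is covered by Section \ref{sec:primes}. Sections \ref{sec:consequences} and \ref{sec:examples} draw the consequences.

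\section{Sums over primes under a change of measure}\label{sec:primes}
In this section all constants are absolute, and
$$\kappa=\frac1{100},\qquad\sigma_0=\frac12+\frac1{\log T},\qquad I=\Big[\frac T2,3T\Big].$$

\subsection{Short polynomials}
Let $(X_p)_p$ be independent uniform variables on the unit circle, and extend $q\mapsto X_q$ multiplicatively to the positive rationals. The \emph{height} of an irreducible fraction $q=m/n$ is $\hgt(q)=mn$. A \emph{polynomial of height at most $N$} is a sum
$$R=\sum_{\hgt(q)\leq N}\widehat R(q)\,X_q,\qquad\text{with norm}\quad\|R\|_2^2=\esper[|R|^2]=\sum_q|\widehat R(q)|^2.$$
We write $R(t)$ for its value at $X_q=q^{-\I t}$. Without the argument $t$, a polynomial always refers to the independent variables $X_p$. Heights are submultiplicative, and translating $t$ changes neither the height nor the norm. The frequencies $\log q$ are $N^{-2}$-separated, so the mean value theorem of \cite{MV74} gives, on any interval $I'$,
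\begin{equation}\label{eq:mv}
\int_{I'}|R(t)|^2\,dt=\big(|I'|+O(N^2)\big)\,\|R\|_2^2.
\end{equation}

\begin{definition}[Short polynomials]
A non-zero polynomial $R$ is short if its height is at most $T^\kappa$. It then defines a measure $\mu_R(dt)=|R(t)|^2\,dt/(T\|R\|_2^2)$ on $I$, of mass $O(1)$.
\end{definition}

The following lemma is in the spirit of the hypercontractivity of the Poisson semigroup \cite{Wei80}.

\begin{lemma}\label{lem:multiplier}
Let $R$ be short and $h\geq1$. For finitely many primes $p$, let $\psi_p$ be a function of $X_p$ with mean zero and
$$|\psi_p|\leq\eps_p=C_0\,p^{-\sigma_0}\min\Big(1,\frac{h\log p}{\log T}\Big).$$
Then $\|R\prod_p(1+\psi_p)\|_2\leq\E^{C\sqrt h}\,\|R\|_2$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Consider first one variable $X$, and a function $\psi$ with mean zero and $|\psi|\leq\eps$. For $0<\tau<1$, let $\mathcal S_\tau$ be the operator $X^j\mapsto\tau^{|j|}X^j$ on $\mathrm L^2$. Write $f=f_0+f_1$, where $f_0$ is the mean of $f$. Then $\|\mathcal S_\tau f\|_2^2\leq\|f\|_2^2-(1-\tau^2)\|f_1\|_2^2$, and
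$$\big|\esper[\psi\,|\mathcal S_\tau f|^2]\big|=\big|\esper[\psi\,(|\mathcal S_\tau f|^2-|f_0|^2)]\big|\leq3\eps\,\|f\|_2\,\|f_1\|_2.$$
Therefore
\begin{align*}
\|(1+\psi)\,\mathcal S_\tau f\|_2^2&\leq(1+\eps^2)\|f\|_2^2+6\eps\|f\|_2\|f_1\|_2-(1-\tau^2)\|f_1\|_2^2\\
&\leq\Big(1+\frac{10\,\eps^2}{1-\tau^2}\Big)\|f\|_2^2.
\end{align*}
The norm of a tensor product of Hilbert space operators is the product of their norms. Take $\tau=p^{-\eta}$ for the variable $X_p$, with $\psi_p=0$ for the primes not listed, and apply the tensor product to $\sum_q\widehat R(q)\hgt(q)^\eta X_q$. Since $(1-\E^{-y})^{-1}\leq1+1/y$, we get
$$\Big\|R\prod_p(1+\psi_p)\Big\|_2^2\leq T^{2\kappa\eta}\exp\Big(10\sum_p\eps_p^2\Big(1+\frac1{\eta\log p}\Big)\Big)\|R\|_2^2.$$
Splitting the sums at $T^{1/h}$ and using Mertens' estimates, we find $\sum_p\eps_p^2\ll1+\log h$ and $\sum_p\eps_p^2/\log p\ll h/\log T$. It remains to choose $\eta=\sqrt h/\log T$.
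\end{proof}

\subsection{Zeros off the critical line}
With $\mu$ the M\"obius function, set
$$M(s)=\sum_{n\geq1}\frac{\mu(n)}{n^s}\,g\Big(\frac{\log n}{2\kappa\log T}\Big),\qquad F(s)=1-\zeta(s)M(s).$$
We use Selberg's twisted second moment, in the following weak form of \cite[Lemma 4]{RS17}. If $T/8\leq T'\leq4T$ and $\hgt(q)\leq T^{6\kappa}$, then
\begin{equation}\label{eq:twisted}
\int_{T'}^{2T'}\!q^{\I t}\,|\zeta(\sigma_0+\I t)|^2\,dt=\int_{T'}^{2T'}\!\Big(\frac{\zeta(2\sigma_0)}{\hgt(q)^{\sigma_0}}+\Big(\frac t{2\pi}\Big)^{1-2\sigma_0}\frac{\zeta(2-2\sigma_0)}{\hgt(q)^{1-\sigma_0}}\Big)dt+O(T^{3/4}).
\end{equation}

\begin{lemma}\label{lem:mollifier}
If $R$ is short, $1/\log T\leq w\leq2$ and $|v|\leq T/4$, then
$$\int_I\big|F(\tfrac12+w+\I t+\I v)\big|^2\,\mu_R(dt)\ll T^{-\kappa w}.$$
\end{lemma}

\begin{proof}
We start on the line $\sigma_0$. Let $M_0$ be the polynomial such that $M_0(t)=M(\sigma_0+\I t)$. The polynomial $RM_0$ has height at most $T^{3\kappa}$, and the moduli of its coefficients sum to $O(T^{2\kappa}\|R\|_2)$. Expand $|RM_0(t)|^2$ and insert \eqref{eq:twisted}. The error terms contribute $O(T\|R\|_2^2)$.

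The kernel $\hgt(q/q')^{\sigma_0-1}$ is positive definite, as a product over the primes of kernels $\tau^{|j-j'|}$ with $0<\tau<1$. Since $\zeta(2-2\sigma_0)<0$, the second main term gives a non-positive contribution. The first main term is $\esper[|\zeta_X|^2X_q]$, where $\zeta_X=\sum_nX_nn^{-\sigma_0}\in\mathrm L^2$. Hence
$$\int_{T/8}^{8T}|R(t)|^2\,|\zeta M(\sigma_0+\I t)|^2\,dt\ll T\,\|R\,\zeta_XM_0\|_2^2+T\,\|R\|_2^2.$$
Now $\zeta_X$ is the limit in $\mathrm L^2$ of $\zeta_{X,y}=\prod_{p\leq y}(1-X_pp^{-\sigma_0})^{-1}$. For $y\geq T$, Fourier inversion gives
$$\zeta_{X,y}M_0=\int_\R\widehat g(\xi)\prod_{p\leq y}(1+\psi_{p,\xi})\,d\xi,\qquad
\psi_{p,\xi}=\frac{X_p\,p^{-\sigma_0}\big(1-p^{-\I\xi/(2\kappa\log T)}\big)}{1-X_p\,p^{-\sigma_0}}.$$
Lemma \ref{lem:multiplier} applies with $h=1+|\xi|$, and $|\widehat g(\xi)|\,\E^{C\sqrt{1+|\xi|}}$ is integrable by \eqref{eq:gevrey}. So $\|R\,\zeta_XM_0\|_2\ll\|R\|_2$, and
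\begin{equation}\label{eq:firstline}
\int_{T/8}^{8T}|R(t)|^2\,|F(\sigma_0+\I t)|^2\,dt\ll T\,\|R\|_2^2.
\end{equation}

Next, consider the holomorphic function
$$w\longmapsto\Big(t\mapsto\E^{w^2}\,T^{\kappa w/2}\,R(t)\,F(\tfrac12+w+\I t)\Big)\in\mathrm L^2([T/4,4T])$$
on the rectangle $1/\log T\leq\Re w\leq2$, $|\Im w|\leq\log T$. Its norm is $O(\sqrt T\,\|R\|_2)$ on the boundary. On the left side, this is \eqref{eq:firstline} for a translate of $R$. On the right side $F\ll T^{-\kappa}$, because the Dirichlet coefficients of $F$ vanish for $n\leq T^\kappa$ and are bounded by the divisor function. On the horizontal sides, the factor $\E^{w^2}$ compensates the trivial bound $F\ll T$. By the maximum principle, for real $w\in[1/\log T,2]$,
$$\int_{T/4}^{4T}|R(t)|^2\,|F(\tfrac12+w+\I t)|^2\,dt\ll T^{1-\kappa w}\,\|R\|_2^2.$$
We conclude by applying this to $R(\cdot-v)$.
\end{proof}

\begin{definition}[Regular points]
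Let $200\leq h\leq\log T$ and $\lambda=h/\log T$. A point $t\in I$ is $h$-regular if it is not the ordinate of a zero and if, for every zero $\rho$,
$$\big|\beta-\tfrac12\big|\leq\lambda\Big(1+\log\Big(1+\frac{|\gamma-t|}\lambda\Big)\Big).$$
\end{definition}

\begin{proposition}[Weighted zero density estimate]\label{prop:density}
For every short polynomial $R$, the points that are not $h$-regular form a set of $\mu_R$-measure $O(\E^{-ch})$.
\end{proposition}

\begin{proof}
Let $t$ be such a point, other than an ordinate. By the symmetry of the zeros, there is a zero with $b=\beta-\frac12>\lambda$ and $|\gamma-t|<\lambda\E^{b/\lambda}$. We have $F(\rho)=1$. The mean value inequality on the disc of centre $\rho$ and radius $1/\log T\leq\lambda/2$ gives
$$1\ll(\log T)^2\int_{\lambda/2}^1\int_{|v|\leq3\lambda T^{w/h}}\big|F(\tfrac12+w+\I t+\I v)\big|^2\,dv\,dw.$$
Integrate against $\mu_R$ and use Lemma \ref{lem:mollifier}. As $1/h\leq\kappa/2$, the measure in question is
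\[\ll\lambda(\log T)^2\int_{\lambda/2}^\infty T^{-\kappa w/2}\,dw\ll h\,\E^{-\kappa h/4}.\qedhere\]
\end{proof}

\subsection{The explicit formula at a regular point}
The next lemma is a variant of formulas of Selberg and Tsang. We include its proof.

\begin{lemma}\label{lem:explicit}
There is an absolute constant $K\geq8$ with the following property. Let $200\leq h\leq(\log T)/K$ and let $t$ be $h$-regular. Set $\lambda=h/\log T$, $a=K\lambda$, $s_0=\frac12+\I t$, $s_1=s_0+a$, and
$$D(s)=\sum_{n\geq2}\frac{\Lambda(n)\,g(\lambda\log n)}{n^s},\qquad\Xi(t)=\sum_\rho\log^+\frac a{|s_0-\rho|}.$$
With $\mathcal M=h+\lambda|D(s_1)|$, there are $O(\mathcal M)$ zeros such that $|\gamma-t|\leq2a$, and
$$\log\zeta(s_0)=\sum_{n\geq2}\frac{\Lambda(n)\,g(\lambda\log n)}{n^{s_1}\log n}-\Xi(t)+O(\mathcal M).$$
\end{lemma}

\begin{proof}
For a zero $\rho$, write $b=\beta-\frac12$ and $v=\gamma-t$, and set $\mathcal N=\sum_\rho a^2/(a^2+v^2)$. Regularity implies
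\begin{equation}\label{eq:cone}
|b|\leq2\lambda+\frac{|v|}4\leq\frac12\sqrt{a^2+v^2}.
\end{equation}
Hence $|s-\rho|^2\asymp\alpha^2+v^2$ for $s=s_0+\alpha$ with $\alpha\geq a$.

Let $\mathcal G(w)=-\int_{1/2}^1g'(y)\,\E^{yw}\,dy$. Then $\mathcal G(0)=1$ and $\mathcal G(w)\ll\max(\E^{\Re w/2},\E^{\Re w})\,(1+|w|)^{-2}$. Moving to the left the contour in
$$D(s)=-\frac1{2\I\pi}\int_{\Re w=2}\frac{\zeta'}\zeta(s+w)\,\mathcal G(w/\lambda)\,\frac{dw}w,$$
we obtain
$$\frac{\zeta'}\zeta(s)+D(s)=-\sum_\rho\frac{\mathcal G((\rho-s)/\lambda)}{\rho-s}+O(\E^{-\alpha/2\lambda}).$$
The remainder accounts for the pole and the trivial zeros. For $w=(\rho-s)/\lambda$, regularity gives $\max(\E^{\Re w/2},\E^{\Re w})\leq\E^{|b|/\lambda}\E^{-\alpha/2\lambda}\ll(1+|w|)\,\E^{-\alpha/2\lambda}$. So, with a constant independent of $K$,
\begin{equation}\label{eq:logder}
\frac{\zeta'}\zeta(s)+D(s)\ll\E^{-\alpha/2\lambda}\Big(\frac{\mathcal N}{Ka}+1\Big)\qquad(\alpha\geq a).
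\end{equation}

Hadamard's formula gives $\sum_\rho\Re\frac1{s_1-\rho}=\Re\frac{\zeta'}\zeta(s_1)+O(\log T)$. We average this sum with its image under $\rho\mapsto1-\overline\rho$. By \eqref{eq:cone},
$$\frac{a-b}{(a-b)^2+v^2}+\frac{a+b}{(a+b)^2+v^2}=\frac{2a\,(a^2-b^2+v^2)}{((a-b)^2+v^2)((a+b)^2+v^2)}\gg\frac a{a^2+v^2}.$$
Together with \eqref{eq:logder}, this yields $\mathcal N\ll a\log T+a|D(s_1)|+\mathcal N/K$. We fix $K$ large enough to absorb the last term. Then
$$\mathcal N+a\,\Big|\frac{\zeta'}\zeta(s_1)\Big|\ll\mathcal M,$$
which proves the bound on the number of zeros. Integrating \eqref{eq:logder} over $\alpha\geq a$ shows that $\log\zeta(s_1)$ equals the sum over $n$ of the statement, up to $O(\mathcal M)$.

On the segment $[s_0,s_1]$, we have $\frac{\zeta'}\zeta(s)=\frac{\zeta'}\zeta(s_1)+\sum_\rho\big(\frac1{s-\rho}-\frac1{s_1-\rho}\big)+O(\log T)$. Therefore
$$\log\zeta(s_0)-\log\zeta(s_1)=\sum_\rho\big(\log(1-z_\rho)+z_\rho\big)+O(\mathcal M),\qquad z_\rho=\frac a{s_1-\rho},$$
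with principal logarithms. By \eqref{eq:cone}, $|z_\rho|\leq2$ and $\sum_\rho|z_\rho|^2\leq4\mathcal N$. For $|z|\leq2$, treating separately $|z|\leq\frac12$ and $|z|>\frac12$, we see that
$$\log(1-z)+z=-\log^+\Big|\frac z{1-z}\Big|+O(|z|^2).$$
Since $z_\rho/(1-z_\rho)=a/(s_0-\rho)$, the proof is complete.
\end{proof}

\begin{theorem}[Selberg's approximation under a change of measure]\label{thm:weighted}
Set $P_x(t)=\sum_{p\leq x}(p^{-1/2-\I t}+\frac12p^{-1-2\I t})$. For every short polynomial $R$ and every $h\geq200$, with $x=T^{1/h}$,
$$\mu_R\Big\{t\in I:\ \big\langle\log\zeta(\tfrac12+\I t)-P_x(t)\big\rangle>Ch\Big\}\ll\E^{-ch}.$$
\end{theorem}

\begin{proof}
Suppose first that $h\leq(\log T)/K$, and keep the notation of Lemma \ref{lem:explicit}. The two polynomials
$$D_1(t)=\lambda D(s_1),\qquad D_2(t)=\sum_{2\leq n\leq x}\frac{\Lambda(n)}{n^{s_0}\log n}\big(1-g(\lambda\log n)\,n^{-a}\big)$$
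have the form $\sum_{n\leq x}c_n\Lambda(n)\,n^{-s_0}$ with $c_n\ll\lambda$. So each $D_i$ is a sum $\sum_{p\leq x}d_p$, where $d_p$ is a combination of positive powers of $X_p$, and $d_p\ll\lambda\log p/\sqrt p$. For $|z|=1$, Lemma \ref{lem:multiplier} applies to $\psi_p=\E^{zd_p}-1$ and gives $\|R\,\E^{zD_i}\|_2\leq\E^{C\sqrt h}\|R\|_2$. By Cauchy's formula,
$$\|R\,D_i^m\|_2\leq m!\,\E^{C\sqrt h}\,\|R\|_2.$$
Take $m=\lfloor h/10\rfloor$. The height of $R\,D_i^m$ is at most $T^{\kappa+1/10}$, so \eqref{eq:mv} yields
$$\mu_R\{|D_i(t)|>h\}\ll\E^{2C\sqrt h}\,(m/h)^{2m}\ll\E^{-ch}.$$
Moreover $\sum_{2\leq n\leq x}\Lambda(n)/(n^{s_0}\log n)=P_x(t)+O(1)$. By Proposition \ref{prop:density} and Lemma \ref{lem:explicit}, outside a set of $\mu_R$-measure $O(\E^{-ch})$,
\begin{equation}\label{eq:good}
\log\zeta(s_0)=P_x(t)-\Xi(t)+O(h)\qquad\text{and}\qquad\#\{\rho:|\gamma-t|\leq2a\}\leq C_1h.
\end{equation}
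If $h>(\log T)/K$, we take $a=1$ in the definition of $\Xi$. Then $P_x=O(1)$, and \eqref{eq:good} holds almost everywhere by \cite[Theorems 9.2 and 9.6(B)]{Tit86}. In both cases $1/\log T\leq a\leq Kh/\log T$.

It remains to discard the points where $\Xi(t)>h^2$. Cut $I$ into intervals $I'$ of length between $1/(2\log T)$ and $1/\log T$. Suppose that \eqref{eq:good} holds at some point of $I'$. Then at most $C_1h$ zeros contribute to $\Xi$ on $I'$, and $\Xi(t)>h^2$ forces $t$ to be within $a\,\E^{-h/C_1}$ of one of their ordinates. This happens on a proportion $O(h^2\E^{-h/C_1})$ of $I'$. Finally, by Sobolev's inequality and \eqref{eq:mv},
$$\sum_{I'}|I'|\,\sup_{I'}|R|^2\ll\int_I\Big(|R(t)|^2+\frac{|R'(t)|^2}{(\log T)^2}\Big)dt\ll T\,\|R\|_2^2.$$
So, outside a set of $\mu_R$-measure $O(\E^{-ch})$, we have \eqref{eq:good} and $\gauge{-\Xi(t)}=\sqrt{\Xi(t)}\leq h$.
\end{proof}

\section{Construction of the Gaussian coupling}\label{sec:coupling}
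We now fix $d$ and the shifts; no constant will depend on the shifts. We couple $\bZ$ with a sum of independent vectors in Sections \ref{subsec:smoothing} and \ref{subsec:sequential}, and this sum with $\bG$ in Section \ref{subsec:gaussian}. Set
$$\bY_p=\Big(X_p\,p^{-1/2-\I u\EX r}+\tfrac12X_p^2\,p^{-1-2\I u\EX r}\Big)_{1\leq r\leq d}.$$
These vectors are independent, centred and $O(p^{-1/2})$. By Hoeffding's inequality, if $\sum_{p\in\mathcal P}1/p\leq v$, then for all integers $m\geq1$,
\begin{equation}\label{eq:subgauss}
\esper\Big[\Big\|\sum_{p\in\mathcal P}\bY_p\Big\|^{2m}\Big]\leq(Cvm)^m.
\end{equation}

\subsection{Smoothing of the blocks of primes}\label{subsec:smoothing}
Let
$$B_j=2^j,\qquad h_j=B_j^{11},\qquad x_j=T^{1/h_j}.$$
Define $J$ by $L^2\leq B_J<2L^2$, and let $j_0$ be a large integer depending only on $d$. The blocks are
$$\bD_J=\sum_{p\leq x_J}\bY_p,\qquad\bD_j=\sum_{x_{j+1}<p\leq x_j}\bY_p\quad(j_0\leq j<J).$$
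Large indices thus correspond to small primes. The sum of $1/p$ is at most $L$ over the block $J$, and at most $8$ over any other block. Let $v_i$ be one plus the sum of $1/p$ over the blocks with index at most $i$. Then
\begin{equation}\label{eq:vi}
v_i\ll\sqrt{B_i}\qquad(j_0-1\leq i\leq J).
\end{equation}

Let $f$ be the positive multiple of $g^{\otimes2d}$ on $\R^{2d}$ such that $\int f^2=1$, and set $f_j(\by)=B_j^d\,f(B_j\by)$. Let $\bxi_j$ be independent vectors with densities $f_j^2$, independent of everything else. We have $\sum_{j\geq j_0}\|\bxi_j\|\leq1$. We shall compare the noisy blocks
$$\bU_j=\bD_j(t)+\bxi_j$$
with the independent vectors $\bD_j+\bxi_j$, whose densities are $\pi_j(\bv)=\esper[f_j(\bv-\bD_j)^2]$. The set of \emph{typical values} is
$$\mathcal V_j=\{\bv:\ \|\bv\|\leq B_j\text{ and }\pi_j(\bv)\geq\E^{-B_j}\}.$$
By \eqref{eq:subgauss} with $v=B_j$, and since the ball of radius $B_j$ has volume $O(B_j^{2d})$,
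\begin{equation}\label{eq:typical}
\int_{\mathcal V_j}\pi_j\geq1-C\E^{-cB_j}.
\end{equation}

\begin{lemma}\label{lem:poly}
For $j_0\leq j\leq J$ and $\bv\in\R^{2d}$, there are real polynomials $Q_j$ and $E_j$ on $\R^{2d}$ such that
$$|f_j(\bv-\by)^2-Q_j(\by)^2|\leq E_j(\by)\quad\text{for all }\by,\qquad\esper[E_j(\bD_j)]\leq\E^{-3B_j}.$$
Moreover $Q_j$ has degree at most $B_j^{10}$, and $E_j$ is a sum of squares of polynomials of degree at most $B_j^{10}$.
\end{lemma}

\begin{proof}
Write $B=B_j$, $\ell=B^{10}$ and $\eps=\E^{-B^2/4}$. In the formula
$$f_j(\bv-\by)=B^d\int\widehat f(\bfeta)\,\E^{-\I B\bfeta\cdot\bv}\,\E^{\I B\bfeta\cdot\by}\,d\bfeta,$$
restrict the integral to $\|\bfeta\|\leq B^3$, replace the last exponential by its Taylor polynomial of degree $\ell-1$, and take the real part. This defines $Q_j$. By \eqref{eq:gevrey}, for $j_0$ large enough,
$$|f_j(\bv-\by)-Q_j(\by)|\leq\eps+CB^d\,\frac{(B^4\|\by\|)^\ell}{\ell!}\leq\Theta(\by),\qquad\Theta(\by)=\eps+\Big(\frac{3\|\by\|}{B^6}\Big)^\ell.$$
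As $\ell$ is even, $\Theta$ is a polynomial. By \eqref{eq:subgauss} with $v=B$,
$$\esper[\Theta(\bD_j)^2]\leq2\eps^2+2(C/B)^\ell\leq3\eps^2.$$
In particular $\esper[Q_j(\bD_j)^2]\ll B^{2d}$. The polynomial $E_j=\eps Q_j^2+2\Theta^2/\eps$ is at least $2|Q_j|\Theta+\Theta^2$, and $\esper[E_j(\bD_j)]\ll\eps B^{2d}$.
\end{proof}

\begin{proposition}[Joint law of the noisy blocks]\label{prop:joint}
Let $j_0\leq i\leq J$, and $\bv_j\in\mathcal V_j$ for $i\leq j\leq J$.
\begin{enumerate}
\item The density of $(\bU_j)_{j\geq i}$ at $(\bv_j)_{j\geq i}$ equals $\prod_{j\geq i}\pi_j(\bv_j)$, with a relative error of at most $\E^{-B_i}$.
\item Given $\bU_j=\bv_j$ for $j\geq i$, the density of $t$ with respect to the uniform law is bounded by $\E^{4B_J}$, and also by $2W(t)/\esper[W]$. Here $W$ is a finite sum of squares of real-valued short polynomials, which involve only the primes $p\leq x_i$.
\end{enumerate}
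\end{proposition}

\begin{proof}
Set $\Pi(t)=\prod_{j\geq i}f_j(\bv_j-\bD_j(t))^2$. The joint density is $\esper[\Pi(t)]$, and the conditional density of $t$ is $\Pi(t)/\esper[\Pi(t)]$. With the polynomials of Lemma \ref{lem:poly} for the points $\bv_j$, put
$$W_0=\prod_{j\geq i}Q_j(\bD_j)^2,\qquad W=\prod_{j\geq i}\big(Q_j(\bD_j)^2+E_j(\bD_j)\big).$$
Expanding the products shows that $|\Pi(t)-W_0(t)|\leq W(t)-W_0(t)$, so
$$2W_0(t)-W(t)\leq\Pi(t)\leq W(t).$$
The real coordinates of $\bD_j$ have height at most $x_j^2$. Thus $W_0$ and $W$ are sums of squares of polynomials of height at most $\prod_{j\geq j_0}T^{2/B_j}\leq T^\kappa$. By \eqref{eq:mv}, their averages over $t$ equal $\esper[W_0]$ and $\esper[W]$, with a relative error $O(T^{-1/2})=O(\E^{-2B_J})$.

These two expectations factor over the blocks. Since $\pi_j(\bv_j)\geq\E^{-B_j}$, the factor with index $j$ is $\pi_j(\bv_j)(1+O(\E^{-2B_j}))$ in both cases. For $j_0$ large enough, this proves the first item and the bound $2W(t)/\esper[W]$. Finally $\Pi(t)/\esper[\Pi(t)]\leq2\prod_{j\geq i}CB_j^{2d}\E^{B_j}\leq\E^{4B_J}$.
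\end{proof}

\subsection{Coupling with independent blocks}\label{subsec:sequential}
We first bound what remains of $\bZ$ once some blocks have been revealed.

\begin{lemma}\label{lem:remainder}
Let $j_0-1\leq i\leq J$, let $\bv_j\in\mathcal V_j$ for $i<j\leq J$, and set $\bv=\sum_{j>i}\bv_j$. Let $\Q$ be the law of $t$ given $\bU_j=\bv_j$ for $j>i$. For some $c_0=c_0(d)\in(0,1]$,
$$\esper_\Q\big[\E^{c_0\gauge{\bZ-\bv}}\big]\leq\E^{Cv_i}.$$
\end{lemma}

\begin{proof}
Let $W$ be given by Proposition \ref{prop:joint} at the index $i+1$, with $W=1$ if $i=J$. Then $\Q$ is bounded by twice a convex combination of measures $\mu_R$. Moreover $\sum_{j>i}\|\bD_j(t)-\bv_j\|\leq1$ almost surely under $\Q$.

Take any integer $k\geq j_0$ such that $h=h_k\geq C'v_i$, where $C'$ is a large constant. Set $\bP=\sum_{p\leq x_k}\bY_p(t)$. Theorem \ref{thm:weighted}, applied to the translates $R(\cdot-u\EX r)$, gives
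$$\Q[\gauge{\bZ-\bP}>Ch]\ll\E^{-ch}.$$
We claim that $\Q[\|\bP-\bv\|>2h]\ll\E^{-ch}$ as well. Let $m=\lfloor h/40\rfloor$.
\begin{itemize}
\item If $k\leq i$, then $\bP-\bv$ is within distance $1$ of $\mathbf A(t)$, where $\mathbf A=\sum_{k\leq j\leq i}\bD_j$. The product $W\|\mathbf A\|^{2m}$ is a sum of squares of polynomials of height at most $T^{\kappa+1/20}$, and $W$ and $\mathbf A$ involve different primes. By \eqref{eq:mv} and \eqref{eq:subgauss},
$$\Q[\|\mathbf A(t)\|>h]\ll(Cv_im/h^2)^m\ll\E^{-ch}.$$
\item If $i<k\leq J$, then $\|\bP-\bv\|\leq1+\sum_{i<j<k}B_j\leq h$.
\item If $k>J$, then $\|\bv\|\leq2B_J\leq h$. The computation of the first case with the weight $1$ gives $\proba[\|\bP\|>h]\ll(CLm/h^2)^m\ll\E^{-ch}$. This suffices, because $\Q\leq\E^{4B_J}\,\proba$ and $h\geq B_J^{11}$.
\end{itemize}
The ratios $h_{k+1}/h_k$ are constant. Hence $\Q[\gauge{\bZ-\bv}>y]\ll\E^{-cy}$ for all $y\geq Cv_i$, and the lemma follows by integration.
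\end{proof}

\begin{proposition}[First coupling]\label{prop:first}
One can couple $t$ with independent vectors $(\bV_j)_{j_0\leq j\leq J}$ of densities $\pi_j$ so that their sum $\bV$ satisfies, for every $A\geq0$ and every $A$-weight,
$$\esper\big[\omega(\bV)\,\E^{\frac{c_0}3\gauge{\bZ-\bV}}\big]\leq C_A\,\esper[\omega(\bV)].$$
\end{proposition}

\begin{proof}
We proceed in the order $j=J,J-1,\ldots,j_0$. Consider the maximal coupling between the density $\pi_j$ and the conditional law of $\bU_j$ given $(\bU_k)_{k>j}$. Use it to generate $\bV_j$ from $(\bU_k)_{k\geq j}$ and fresh randomness.

Let $\mathcal F_i$ be generated by the $\bU_j$ and $\bV_j$ with $j>i$. The conditional law of $(t,\bU_i)$ given $\mathcal F_i$ is the same as given $(\bU_j)_{j>i}$. So $\bV_i$ has density $\pi_i$ and is independent of $\mathcal F_i$. It follows that the $\bV_j$ are independent, and that $\bV_{\leq i}=\sum_{j\leq i}\bV_j$ is independent of $\mathcal F_i$. Write $\bV_{>i}=\bV-\bV_{\leq i}$.

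Say that the step $j$ succeeds if $\bU_j=\bV_j\in\mathcal V_j$, and let $\Omega_i\in\mathcal F_i$ be the event that all the steps $j>i$ succeed. On $\Omega_i$, Proposition \ref{prop:joint} shows that the conditional density of $\bU_i$ is at least $(1-2\E^{-B_i})\pi_i$ on $\mathcal V_i$. By \eqref{eq:typical},
$$\proba[\text{step $i$ fails}\mid\mathcal F_i]\ll\E^{-cB_i}\quad\text{on }\Omega_i.$$
We add a step $j_0-1$ which always fails. It obeys the same bound, as $j_0$ is a constant.

Let $\Omega_i'\subset\Omega_i$ be the event that the first failure occurs at the step $i$. We have
$$\omega(\bV)\,\E^{\frac{c_0}3\gauge{\bZ-\bV}}\ll\omega(\bV_{>i})\;\E^{(A+1)\|\bV_{\leq i}\|}\;\E^{\frac{c_0}3\gauge{\bZ-\bV_{>i}}}.$$
Conditionally on $\mathcal F_i$, apply H\"older's inequality with exponents $(3,3,3)$ to $1_{\Omega_i'}$ and the two exponentials. By \eqref{eq:subgauss} and Lemma \ref{lem:remainder},
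$$\esper\big[1_{\Omega_i'}\,\omega(\bV)\,\E^{\frac{c_0}3\gauge{\bZ-\bV}}\big]\leq\E^{C_Av_i-cB_i}\,\esper[\omega(\bV_{>i})].$$
By independence and Jensen's inequality,
$$\esper[\omega(\bV)]\geq\esper[\omega(\bV_{>i})]\,\esper\big[\E^{-A\|\bV_{\leq i}\|}\big]\geq\E^{-C_Av_i}\,\esper[\omega(\bV_{>i})].$$
The series $\sum_i\E^{2C_Av_i-cB_i}$ is $O_A(1)$ by \eqref{eq:vi}, and the events $\Omega'_i$ form a partition.
\end{proof}

\subsection{Coupling with the Gaussian vector}\label{subsec:gaussian}
The second coupling involves only independent variables. A blockwise Gaussian approximation of the random Euler product also appears in \cite{SW20}.

\begin{proposition}[Second coupling]\label{prop:second}
One can couple $\bV$ and $\bG$ so that, for all $A,A'\geq0$ and every $A$-weight,
$$\esper\big[\omega(\bG)\,\E^{A'\|\bV-\bG\|}\big]\leq C_{A,A'}\,\esper[\omega(\bG)].$$
\end{proposition}

\begin{proof}
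We realise $\bV$ as $\sum_{p\leq x_{j_0}}\bY_p$ plus a vector of norm at most $1$. For $m\geq0$, let $\mathcal Q_m$ be the set of primes $p\leq T$ with $2^m\leq\log_2p<2^{m+1}$. The sum of $1/p$ over $\mathcal Q_m$ is bounded. Let $\bG_m$ be the part of $\bG$ that comes from $\mathcal Q_m$, and $\mathbf A_m$ the same sum with $X_p$ in place of $\Gamma_p$.

These two vectors have the same covariance, and the third absolute moments of their terms sum to $O(b_m)$, where $b_m=2^{-2^{m-1}}$. Lindeberg's replacement method, applied to indicator functions mollified at the scale $b_m^{1/4}$, bounds their Prokhorov distance by $O(b_m^{1/4})$; compare \cite[Chapter 10]{Pol02}. By Strassen's theorem, we can couple $(X_p)_{p\in\mathcal Q_m}$ and $\bG_m$ so that
$$\proba\big[\|\mathbf A_m-\bG_m\|>Cb_m^{1/4}\big]\ll b_m^{1/4}.$$
We do this independently for each $m$, and we set
$$\bE_m=\sum_{p\in\mathcal Q_m,\ p\leq x_{j_0}}\bY_p-\bG_m,\qquad\delta_m=\esper\big[\E^{A\|\bG_m\|}\big(\E^{A'\|\bE_m\|}-1\big)\big].$$
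The vectors $\bG_m$ and $\bE_m$ are uniformly sub-Gaussian, so $\delta_m=O_{A,A'}(1)$. Only $O(1)$ sets $\mathcal Q_m$ contain a prime larger than $x_{j_0}$. For the other sets, Chebyshev's inequality for the terms in $X_p^2$ gives $\proba[\|\bE_m\|>2^{-m}]\ll4^{-m}$. By the Cauchy--Schwarz inequality, these sets have $\delta_m=O_{A,A'}(2^{-m})$. Hence $\sum_m\delta_m=O_{A,A'}(1)$.

For every $\by$, we have $\omega(\by)\leq C_A\,\esper[\omega(\by+\bG_m)]$, and therefore
$$\esper\big[\omega(\by+\bG_m)\,\E^{A'\|\bE_m\|}\big]\leq\esper[\omega(\by+\bG_m)]+\delta_m\,\omega(\by)\leq(1+C_A\delta_m)\,\esper[\omega(\by+\bG_m)].$$
Since $\|\bV-\bG\|\leq1+\sum_m\|\bE_m\|$, it suffices to apply this inequality to each $m$ in turn.
\end{proof}

\begin{theorem}[Gaussian coupling]\label{thm:coupling}
For every $d\geq1$, there are $c_*>0$ and $T_0$ with the following property. For $T\geq T_0$ and any shifts in $[-\frac T2,\frac T2]$, one can couple $t$ and $\bG$ so that, for every $A\geq0$ and every $A$-weight $\omega$,
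$$\esper\big[\omega(\bG)\,\E^{c_*\gauge{\bZ-\bG}}\big]\leq C(d,A)\,\esper[\omega(\bG)].$$
\end{theorem}

\begin{proof}
Glue the two couplings along $\bV$, and take $c_*=c_0/6$. We have
$$\omega(\bG)\leq\sqrt{\omega(\bG)\,\omega(\bV)}\;\E^{A\|\bV-\bG\|/2},\qquad\gauge{\bZ-\bG}\leq\gauge{\bZ-\bV}+1+2\|\bV-\bG\|.$$
By the Cauchy--Schwarz inequality, the square of the expectation to be bounded is
$$\ll\esper\big[\omega(\bV)\,\E^{\frac{c_0}3\gauge{\bZ-\bV}}\big]\;\esper\big[\omega(\bG)\,\E^{(A+1)\|\bV-\bG\|}\big].$$
We conclude with Propositions \ref{prop:first} and \ref{prop:second}, since $\esper[\omega(\bV)]\leq\esper[\omega(\bG)\,\E^{A\|\bV-\bG\|}]$.
\end{proof}

\section{Speed of convergence and large deviations}\label{sec:consequences}
In this section $d=1$ and the shift is $0$. The law $\nu$ of $G$ has density $\varphi(z)=\E^{-|z|^2/L}/(\pi L)$. We set $H=\gauge{Z-G}$, and we denote by $\mathcal B^1$ the closed $1$-neighbourhood of a set $\mathcal B\subset\C$. For an integer $n\geq1$,
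\begin{equation}\label{eq:move}
H<n\quad\Longrightarrow\quad Z=G+y-\xi\quad\text{with }|y|\leq n\text{ and }0\leq\xi\leq n^2.
\end{equation}

\subsection{Local estimates and convex distance}
Let $|v|\leq AL$. Then $\varphi(v+y)\leq\varphi(v)\,\E^{2A|y|}$, so the weight $\omega(z)=\E^{-(2A+1)|z-v|}$ has mean $O(\varphi(v))$. Theorem \ref{thm:coupling} gives, for all $h\geq0$,
\begin{equation}\label{eq:local}
\proba[\,|G-v|\leq1,\ H\geq h\,]\leq C_A\,\E^{-c_*h}\,\varphi(v).
\end{equation}

\begin{proposition}[Local lower bound]
For every $A$, there is a radius $r_A$ such that $\proba[|Z-v|\leq r_A]\geq\varphi(v)$ for all $v\in\C$ with $|v|\leq AL$.
\end{proposition}

\begin{proof}
By Jensen's inequality, $\proba[|G-v|\leq1]\geq\pi\E^{-1/L}\varphi(v)\geq2\varphi(v)$. Subtract \eqref{eq:local} with $h$ large enough, and use \eqref{eq:move}.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\mathcal B$ and $(\mathcal B_n)_{n\geq1}$ be Borel subsets of $\C$. Suppose that $G\in\mathcal B_n$ whenever $H<n$ and exactly one of $Z$ and $G$ lies in $\mathcal B$. Then
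$$|\proba[Z\in\mathcal B]-\nu(\mathcal B)|\ll\E^{-L}+\sum_{n\geq1}\E^{-c_*n}\,\nu(\mathcal B_n^1).$$
\end{lemma}

\begin{proof}
The left-hand side is at most
$$\proba[|G|>L]+\sum_{n\geq1}\proba[G\in\mathcal B_n,\ |G|\leq L,\ H\geq n-1].$$
The first term equals $\E^{-L}$. For the others, integrate \eqref{eq:local} over the points $v\in\mathcal B_n^1$ with $|v|\leq2L$.
\end{proof}

\begin{theorem}[Berry--Esseen estimate for $\log\zeta$]\label{thm:convex}
Uniformly over the convex Borel sets $\mathcal C\subset\C$,
$$\proba\bigg[\frac{\log\zeta(\frac12+\I t)}{\sqrt{L/2}}\in\mathcal C\bigg]=\frac1{2\pi}\iint_{\mathcal C}\E^{-\frac{x^2+y^2}2}\,dx\,dy+O\Big(\frac1{\sqrt{\log\log T}}\Big).$$
\end{theorem}

\begin{proof}
Let $\mathcal B=\sqrt{L/2}\;\mathcal C$. By \eqref{eq:move}, Lemma \ref{lem:compare} applies with $\mathcal B_n=\{z:\dist(z,\partial\mathcal B)\leq2n^2\}$. The $\eps$-neighbourhood of the boundary of a planar convex set has standard Gaussian measure $O(\eps)$; see \cite[Section 2.1]{MN22}. So $\nu(\mathcal B_n^1)\ll n^2/\sqrt L$.
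\end{proof}

\begin{remark}
Any better rate would have a consequence for the zeros. Suppose that the error is $o(L^{-1/2})$, and let $\chi$ be the projection of $\R$ onto $[-b\sqrt L,b\sqrt L]$, with $b\geq1$ fixed. Then $\esper[\chi(\Re Z)]=o(1)$. The function $x-\chi(x)$ is $1$-Lipschitz and vanishes on this interval, and $\esper[|Z-G|^2]\ll1$. So $\esper[\Re Z-\chi(\Re Z)]\ll1/b$, and $\esper[\Re Z]\to0$. By Littlewood's lemma \cite[Chapter 9]{Tit86},
$$\esper[\Re Z]=\frac{2\pi}T\sum_{T<\gamma\leq2T}\big(\beta-\tfrac12\big)_++o(1).$$
Almost all zeros would then lie within $o(1/\log T)$ of the critical line. We know no unconditional proof of this.
\end{remark}

\subsection{Probabilities of half-planes and sectors}

\begin{theorem}[Normality zone]\label{thm:deviations}
There is an absolute constant $c_1>0$ such that, uniformly for $0\leq V\leq c_1L$ and for angles $\phi$ and $\phi_1\leq\phi_2$ in $[-\frac\pi2,\frac\pi2]$,
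\begin{align*}
\proba\big[\Re(\E^{-\I\phi}Z)\geq V\big]&=\Big(1+O\Big(\frac{V+\sqrt L}L\Big)\Big)\int_V^\infty\frac{\E^{-x^2/L}}{\sqrt{\pi L}}\,dx,\\
\proba\big[\,|Z|\geq V,\ \phi_1\leq\arg Z\leq\phi_2\big]&=\Big(\frac{\phi_2-\phi_1}{2\pi}+O\Big(\frac{V+\sqrt L}L\Big)\Big)\,\E^{-V^2/L}.
\end{align*}
If $V\leq c_1L^{2/3}$, both formulas hold for all angles in $[-\pi,\pi]$.
\end{theorem}

The angle $\phi=0$ corresponds to $\log|\zeta|$, and the angles $\pm\frac\pi2$ to $\pm\pi S(t)$. Replacing $L$ by $\log\log T$ does not affect the error terms. In particular, \eqref{eq:clt} holds for $0\leq V=o(\log\log T)$.

\begin{proof}
Take $c_1=\min(\frac12,\frac{c_*}8)$, so that $\E^{-L}\ll\E^{-V^2/L}/\sqrt L$. Set $m_n=n$ when the angles are restricted to $[-\frac\pi2,\frac\pi2]$, and $m_n=2n^2$ in the second case. For $x\geq V-m_n-1$,
\begin{equation}\label{eq:gain}
\E^{-x^2/L}\leq\E^{-V^2/L}\exp\Big(\frac{2V\min(V,m_n+1)}L\Big)\leq\E^{-V^2/L}\,\E^{c_*n/2}.
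\end{equation}
In the second case we used $\min(V,3n^2)\leq n\sqrt{3V}$.

For the half-plane, \eqref{eq:move} allows us to take
$$\mathcal B_n=\{z:\ V-m_n\leq\Re(\E^{-\I\phi}z)\leq V+2n^2\}.$$
Indeed, if $\cos\phi\geq0$, then subtracting $\xi$ cannot increase $\Re(\E^{-\I\phi}z)$. By \eqref{eq:gain}, $\nu(\mathcal B_n^1)\ll n^2\,\E^{c_*n/2}\,\E^{-V^2/L}/\sqrt L$. So Lemma \ref{lem:compare} gives an error $O(\E^{-V^2/L}/\sqrt L)$. The Gaussian tail is of order $\E^{-V^2/L}\sqrt L/(V+\sqrt L)$, whence the first formula.

If $\mathcal B$ is the sector, then $\nu(\mathcal B)=\frac{\phi_2-\phi_1}{2\pi}\E^{-V^2/L}$. Since $|Z+\xi|\geq|Z|$ when $\Re Z\geq0$, we can take
$$\mathcal B_n=\{z:\ |z|\geq V-m_n,\ \dist(z,\partial\mathcal B)\leq2n^2\}.$$
The part of $\mathcal B_n^1$ where $|z|\leq V+3n^2$ has area $O(n^4(V+1))$, and \eqref{eq:gain} bounds the density on it. The remaining part lies within $3n^2$ of two rays, so it meets each circle centred at $0$ in arcs of total length $O(n^2)$. Hence
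$$\nu(\mathcal B_n^1)\ll\frac{n^4(V+1)}L\,\E^{c_*n/2-V^2/L}+\frac{n^2}L\int_V^\infty\E^{-r^2/L}\,dr\ll n^4\,\E^{c_*n/2}\;\frac{V+\sqrt L}L\;\E^{-V^2/L},$$
and Lemma \ref{lem:compare} gives the second formula.
\end{proof}

\begin{remark}
The zone $o(L)$ cannot be enlarged to $O(L)$. If \eqref{eq:clt} held uniformly for $0\leq V\leq3L$, integration against $4\E^{4V}\,dV$ would give $\esper[|\zeta(\frac12+\I t)|^4]\geq(1+o(1))(\log T)^4$. But this moment is asymptotic to $(\log T)^4/2\pi^2$, by Ingham's theorem \cite[Chapter 7]{Tit86}.
\end{remark}

\section{Examples with several shifts}\label{sec:examples}
We end with two applications of Theorem \ref{thm:coupling} in higher dimension. We write $H=\gauge{\bZ-\bG}$.

\subsection{Joint moments of small order}
Under the Riemann hypothesis, exponential moments of $S(t)$ are bounded in \cite{Naj20}, and shifted moments of $|\zeta|$ in \cite{Cur24}. For small exponents, the next result is unconditional, and its constant tends to $1$.

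\begin{theorem}[Laplace transform near the origin]\label{thm:moments}
There is $c_2=c_2(d)>0$ such that, uniformly in the shifts and in the vectors $\bk\in\C^d$ with $\|\bk\|\leq c_2$ and $\Re k\EX r\geq0$ for all $r$,
$$\esper\Big[\exp\Big(2\Re\sum_{r=1}^dk\EX rZ\EX r\Big)\Big]=\big(1+O(\|\bk\|)\big)\exp\Big(\sum_{p\leq T}\frac1p\,\Big|\sum_{r=1}^dk\EX r\,p^{-\I u\EX r}\Big|^2\Big).$$
\end{theorem}

\begin{proof}
Set $\ell(\bz)=2\Re\sum_rk\EX rz\EX r$. For $c_2\leq\frac12$, the function $\omega=\E^\ell$ is a $1$-weight, and the exponential on the right-hand side is $\esper[\omega(\bG)]$. The sign condition on $\bk$ gives
$$-2d\,\|\bk\|\,(H+H^2)\leq\ell(\bZ-\bG)\leq2d\,\|\bk\|\,H.$$
So $|\omega(\bZ)-\omega(\bG)|\ll\|\bk\|\,\omega(\bG)\,\E^{c_*H}$ if $c_2\leq c_*/4d$, and Theorem \ref{thm:coupling} applies.
\end{proof}

\subsection{Sign changes of the argument}
The number of sign changes of $S$ in $[T,2T]$ is the largest $n$ for which there are points $t_0<\cdots<t_n$ of this interval, none of them an ordinate, with $S(t_{j-1})S(t_j)<0$ for all $j$. Recall that
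$$S(t)=N(t)-1-\frac{\vartheta(t)}\pi,$$
where $N$ counts the zeros, and the Riemann--Siegel function satisfies $0<\vartheta'\leq\frac12\log T$ on $I$.

\begin{theorem}[Number of sign changes]\label{thm:signs}
The number of sign changes of $S$ in $[T,2T]$ lies between two positive constant multiples of
$$\frac{T\log T}{\sqrt{\log\log T}}.$$
\end{theorem}

\begin{proof}
Take $d=2$, with the shifts $0$ and $u=b/\log T$, where $b\geq1$ is fixed. Write
$$\Im G\EX1=Y+Y',\qquad\Im G\EX2=Y-Y'.$$
The Gaussian variables $Y$ and $Y'$ are $1$-Lipschitz functions of $\bG$. They are independent, because $\Im G\EX1$ and $\Im G\EX2$ have the same variance. By Mertens' theorem,
$$\sigma^2=\operatorname{var}(Y')=\frac14\sum_{p\leq T}\frac{1-\cos(u\log p)}p\ \xrightarrow[T\to\infty]{}\ \frac14\int_0^b\frac{1-\cos y}y\,dy,$$
and $\operatorname{var}(Y)=L/2-\sigma^2$.

\emph{Lower bound.} The event $\{|Y|\leq1,\ Y'\geq\sigma\}$ has probability at least $c/\sqrt L$. Theorem \ref{thm:coupling} with the weight $\E^{-|Y|}$ gives
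$$\proba[\,|Y|\leq1,\ H\geq\sigma/2\,]\leq C\,\E^{-c_*\sigma/2}/\sqrt L.$$
For $T$ large, the constants do not depend on $b$, and the limit of $\sigma$ tends to infinity with $b$. We fix $b$ so that $\sigma>2$ and $C\E^{-c_*\sigma/2}\leq c/2$. With probability at least $c/(2\sqrt L)$, we then have
$$\pi S(t)\geq Y+Y'-H>0>Y-Y'+H\geq\pi S(t+u).$$
A subset of $[T,2T]$ of measure $\gg T/\sqrt L$ contains $\gg T/(u\sqrt L)$ points of $[T,2T-u]$ at mutual distances larger than $u$. Each of them gives a different sign change.

\emph{Upper bound.} Take $b=1$. All the jumps of $S$ are positive. So, whenever $S$ passes from a positive to a negative value, there is a point $\tau$ in between where $S$ is continuous and vanishes. At such a point $\vartheta(\tau)/\pi$ is an integer, so these points are more than $u$ apart. Since $N$ is non-decreasing, every $t\in(\tau-u,\tau)$ satisfies $S(t)\leq1$ and $S(t+u)\geq-1$. The number of sign changes is therefore
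$$\ll1+T\log T\;\proba[\,S(t)\leq1,\ S(t+u)\geq-1\,].$$
On this event $|Y|\leq\pi+H+|Y'|$. By Theorem \ref{thm:coupling} with the weight $\E^{c_*(|Y'|-|Y|)}$, its probability is
\[\ll\esper\big[\E^{c_*(|Y'|-|Y|)}\,\E^{c_*H}\big]\ll\esper\big[\E^{c_*|Y'|}\big]\;\esper\big[\E^{-c_*|Y|}\big]\ll\frac1{\sqrt L}.\qedhere\]
\end{proof}

\end{document}
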